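\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{THM}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\bits}[1]{\{0,1\}^{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmin}{\mathrm{H}_{\infty}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\LExt}{\mathrm{LExt}}
\newcommand{\CB}{\mathrm{CB}}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Samp}{\mathrm{Samp}}
\newcommand{\Seed}{\mathrm{Seed}}
\newcommand{\bA}{\mathbf{A}}
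\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cY}{\mathcal{Y}}

\title{\textbf{Extractors for Sum of Two Sources with Optimal Entropy Loss}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study extraction from the sum $\bX+\bY$ of two independent sources on $n$ bits. Chattopadhyay and Liao (STOC, 2022) gave an explicit extractor for min-entropy $k\ge\poly(\log n)$ with polynomially small error and $k^{\Omega(1)}$ output bits. Recent constructions output nearly $k$ bits, but they need min-entropy at least $n^{1-c}$ for a small constant $c$.

Our main result is an explicit extractor for min-entropy $k\ge\poly(\log n)$ that outputs $\lfloor k-2\log(1/\eps)\rfloor$ bits, for any error $\eps\ge n^{-O(1)}$. Only $\bX$ needs min-entropy $k$, while polylogarithmic min-entropy suffices for $\bY$. The output is close to uniform even given $\bY$. For extractors with this property, the output length is optimal up to an additive constant.

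We also construct a polynomial-time extractor for polylogarithmic min-entropy whose error is a multiplicative factor $1+n^{-\Omega(1)}$ together with a \emph{negligible} additive term. It outputs all but polylogarithmically many bits of the entropy. Both results apply to affine sources, interleaved sources and small-space sources.
\end{abstract}

\section{Introduction}
A randomness extractor turns a sample from a defective random source into nearly uniform bits. The quality of a source $\bX$ is measured by its \emph{min-entropy} $\hmin(\bX)=\min_x\log(1/\Pr[\bX=x])$. A source on $\bits n$ with min-entropy at least $k$ is called an $(n,k)$-source. No single function extracts from all such sources, so a deterministic extractor has to rely on some further structure. The following structure was proposed by Chattopadhyay and Li~\cite{CL16}.

\begin{definition}
An \emph{$(n,k,2)$-sumset source} is a source $\bX+\bY$, where $\bX$ and $\bY$ are independent $(n,k)$-sources and the sum is over $\F_2^n$. A function $\Ext:\bits n\to\bits m$ is an extractor for these sources with error $\eps$ if $\Ext(\bX+\bY)$ is always within statistical distance $\eps$ of the uniform distribution $\bU_m$.
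\end{definition}

This model contains two independent sources, affine sources and interleaved sources, and small-space sources reduce to it. Chattopadhyay and Liao~\cite{CL22} were the first to handle low min-entropy. Their main theorem gives, for $k\ge\log^C n$, an explicit extractor with error $n^{-\Omega(1)}$ and output length $k^{\Omega(1)}$. Li~\cite{Li23} then reached min-entropy $O(\log n)$, with constant error and one output bit.

Two recent works obtain long outputs and much smaller error when the entropy is high. Doron and Goodman~\cite{DG26} output $k-o(k)$ bits with error $2^{-n^{\Omega(1)}}$ for $k\ge n^{1-c}$, where $c>0$ is a small constant. Li~\cite{Li26} outputs $k-2\log(1/\eps)-10$ bits when $k=\Omega(n)$, for errors down to $2^{-\Omega(n)}$. For polylogarithmic min-entropy, the longest output we know of in the literature is still the $k^{\Omega(1)}$ of \cite{CL22}.

For two \emph{separate} sources, a long output is easy to obtain from a short one. One extracts a seed that is independent of $\bX$ and applies a seeded extractor to $\bX$ (see \cite{Li16}). This does not work for a sum, because the extractor never sees $\bX$ by itself. Shaltiel~\cite{Sha08} showed how to reuse a $d$-bit seed on the source it came from, but his argument needs the seed to have error below $2^{-d}$. At polylogarithmic min-entropy only polynomially small error is known. This limits $d$ to $O(\log n)$, which is far shorter than the seeds of the known linear extractors with small entropy loss.

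We remove this obstacle and match the output length of the leftover hash lemma.

\begin{THM}\label{thm:main}
There is a universal constant $C$ such that the following holds. Let $0<\eps\le1/2$, and let $n\ge2$ and $k$ be integers with $\log^C(n/\eps)\le k\le n$. There is a function $\Ext:\bits n\to\bits m$, computable in time $\poly(n/\eps)$, with
\[ m=\lfloor k-2\log(1/\eps)\rfloor, \]
such that all independent $\bX,\bY$ with $\hmin(\bX)\ge k$ and $\hmin(\bY)\ge\log^C(n/\eps)$ satisfy
\[ (\bY,\Ext(\bX+\bY))\approx_\eps(\bY,\bU_m). \]
\end{THM}

For $\eps=n^{-O(1)}$ the extractor runs in polynomial time. It keeps the entropy requirement and error of \cite[Theorem 1]{CL22}, and raises the output length from $k^{\Omega(1)}$ to $k-2\log(1/\eps)$.

No extractor for $(n,k,2)$-sumset sources with error below $1/2$ can output more than $k$ bits, since $\bX$ and $\bY$ may be uniform on the same $k$-dimensional subspace. For the guarantee in Theorem~\ref{thm:main}, the loss of $2\log(1/\eps)$ bits is also necessary. Taking $\bY$ uniform shows that $(x,y)\mapsto\Ext(x+y)$ is a strong seeded extractor. Hence $m\le k-2\log(1/\eps)+O(1)$ whenever $k\le n-O(1)$, by the lower bound of Radhakrishnan and Ta-Shma~\cite{RT00}.

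Our second theorem concerns the error. In polynomial time, we can make the additive error negligible if we allow a multiplicative error very close to $1$.

\begin{THM}\label{thm:mult}
There is a universal constant $C$ such that the following holds. Let $0<\eps,\delta\le1/2$ and $k_0=\lceil\log^C(n/(\eps\delta))\rceil$, and let $k$ be an integer with $k_0<k\le n$. There is a function $\Ext:\bits n\to\bits{k-k_0}$, computable in time $\poly(n/\delta)$, such that for all independent $\bX,\bY$ with $\hmin(\bX)\ge k$ and $\hmin(\bY)\ge k_0$, and every set $\mathcal E$,
\[ \Pr[(\bY,\Ext(\bX+\bY))\in\mathcal E]\le(1+\delta)\Pr[(\bY,\bU_{k-k_0})\in\mathcal E]+\eps. \]
\end{THM}

The running time does not depend on $\eps$. For example, $\delta=1/n$ and $\eps=2^{-\log^2n}$ give a polynomial-time extractor for polylogarithmic min-entropy. Every event that has negligible probability under a uniform string still has negligible probability under its output. Multiplicative guarantees of this kind have been studied for samplable sources~\cite{AASY16,BCGSZ26}. For two separate sources, the closest result is the condenser of Ben-Aroya, Cohen, Doron and Ta-Shma~\cite{BCDT19}, which has negligible error and a small entropy gap.

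\subsection{Applications}
\paragraph{Affine and interleaved sources.}
A source that is uniform on a $k$-dimensional affine subspace is an $(n,k,2)$-sumset source. An interleaving of two independent sources is their concatenation with the coordinates permuted in a fixed, unknown way. It is the sum of the two sources, each padded with zeros. Theorem~\ref{thm:main} therefore gives the following.

\begin{corollary}
There is a constant $C$ such that for $k\ge\log^C(n/\eps)$, one can extract $\lfloor k-2\log(1/\eps)\rfloor$ bits with error $\eps$ in time $\poly(n/\eps)$ from affine sources of dimension $k$. The same holds for interleavings of an $(n,k)$-source with an independent $(n,\log^C(n/\eps))$-source.
\end{corollary}

\paragraph{Small-space sources.}
A space-$S$ source is the output of a random branching program of width $2^S$~\cite{KRVZ11}. It is shown in \cite[Section 4]{CL22} that such a source with min-entropy $k_1+k_2+2S+2\log(n/\eps)$ is $3\eps$-close to a convex combination of concatenations of two independent sources, with min-entropies at least $k_1$ and $k_2$. Our extractors allow $k_2$ to be polylogarithmic, so nearly all the remaining entropy can go into $k_1$. This improves the output length $(k-2S)^{\Omega(1)}$ of \cite{CL22}.

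\begin{corollary}
There is a constant $C$ such that for $k\ge2S+2\log^C(n/\eps)$, one can extract at least $k-2S-\log^C(n/\eps)$ bits with error $\eps$ in time $\poly(n/\eps)$ from space-$S$ sources of min-entropy $k$.
\end{corollary}

Both corollaries have multiplicative versions, obtained in the same way from Theorem~\ref{thm:mult}.

\subsection{Open Problems}
We do not obtain negligible \emph{statistical} error in polynomial time at polylogarithmic min-entropy. That would require removing the factor $1+\delta$ from Theorem~\ref{thm:mult}, and it is the main problem we leave open. In particular, the extractors of \cite{DG26,Li26} have smaller statistical error than ours in the range where they apply.

We also extract only the entropy of one summand. Can one extract all the min-entropy of $\bX+\bY$ when it is much larger, as it is for interleaved sources? Finally, is a long output possible when $k=O(\log n)$?

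\section{Overview of Proofs}
\subsection{A Seed with Multiplicative Error}
We begin with the reduction of \cite{CL22}, which adapts the framework of Chattopadhyay and Zuckerman~\cite{CZ19} to sums. It maps $\bX+\bY$ to polynomially many rows. Outside a small set of bad rows, any few rows are almost independent. We let each row have $d$ bits and apply a monotone resilient function to each of the $d$ columns. Call the result $\Seed(\bX+\bY)$.

Its statistical error is only polynomially small, but we can say more about each individual value. Whether the bad rows \emph{could} make the result equal to a given $s$ is a constant-depth function of the good rows. Braverman's theorem therefore lets us treat the columns as independent, and the probability of this event is at most $(1/2+n^{-\Omega(1)})^d$. For polylogarithmic $d$ this is $(1+n^{-\Omega(1)})2^{-d}$.

This pointwise bound can replace the error $2^{-d}$ in the seed-reuse argument of \cite{GRS06,Sha08}. Let $E_s$ be a linear extractor with seed $s$. If we fix $E_s(\bX)$ and some entropy remains in $\bX$, the bound still applies. So the seed behaves as if it were independent of the extractor's output. This proves Theorem~\ref{thm:mult}.

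\subsection{Recovering the Remaining Entropy}
The argument above must leave polylogarithmically many bits of entropy in $\bX$. To recover them we follow the proof of the leftover hash lemma~\cite{ILL89}. We fix $y$ and bound the probability that two independent samples $x,x'$ give the same output. The seed $s$ is kept as part of the output, as it also is in \cite{Li26}.

For a typical $s$ we have two linear maps. The map $h_s$ extracts all but polylogarithmically many bits of $\bX$. The short map $c_s$ separates almost all points of $\bX$ in the same fiber of $h_s$. We append a universal hash of $c_s(x+y)$ to the output. The key of the hash is an inner product computed from a prefix of $h_s(x+y)$.

We must show that this key is uniform even given the event $\Seed(x+y)=\Seed(x'+y)=s$, which depends on all of $x$, $x'$ and $y$. We bound the indicator of the event from above by a low-degree polynomial in the rows, with almost the same expectation. Each row can be computed with little communication between a party holding $(x,x')$ and a party holding $y$. The polynomial is therefore a sum of few products $\varphi(x,x')\psi(y)$. An inner product has negligible correlation with each such product, and the collision bound follows.

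\paragraph{Organization.}
Section~\ref{sec:prelim} collects the tools we use. Section~\ref{sec:ext} states the main lemma about $\Seed$ and derives both theorems from it. Section~\ref{sec:seed} proves the main lemma.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and Min-entropy}
Logarithms are in base $2$. We identify $\bits n$ with $\F_2^n$, and with $\F_{2^n}$ through a linear isomorphism. We write $\Delta$ for statistical distance, and $\bX\approx_\eps\bY$ for $\Delta(\bX;\bY)\le\eps$. We also write
\[\dist(\bR\mid\bW)=\Delta\big((\bR,\bW);(\bU,\bW)\big),\]
where $\bU$ is uniform and independent of $\bW$. This quantity cannot increase when part of $\bW$ is dropped. A source is \emph{flat} if it is uniform on its support. For integer $k$, every $(n,k)$-source is a convex combination of flat sources on $2^k$ points.

\begin{lemma}[chain rule \cite{MW97}]\label{lem:chain}
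If $\bW$ takes at most $2^w$ values, then $\hmin(\bX\mid\bW=v)\ge\hmin(\bX)-w-\log(1/\eps)$ with probability at least $1-\eps$ over $v\sim\bW$.
\end{lemma}

\subsection{Seeded Extractors and Samplers}
A function $E(x,s)$ is a \emph{strong $(k,\eps)$-extractor} if $\dist(E(\bX,\mathbf S)\mid\mathbf S)\le\eps$ for every $(n,k)$-source $\bX$ and an independent uniform $\mathbf S$. It is \emph{linear} if $E_s=E(\cdot,s)$ is linear for every $s$.

\begin{lemma}[\cite{Tre01,RRV02}]\label{lem:trev}
There is a constant $C_1\ge1$ such that for all $k\le n$, $\eps\le1/2$, $\lambda\ge C_1\log^3(n/\eps)$ and $m\le k-\lambda$, there is an explicit linear strong $(k,\eps)$-extractor $\bits n\times\bits\lambda\to\bits m$.
\end{lemma}

\begin{lemma}[\cite{Li16}]\label{lem:li}
There is a constant $C_2$ such that for all large $N$ and $\log^{C_2}N\le k\le N$, there is an explicit linear strong $(k,1/N)$-extractor on $N$-bit inputs with seed length at most $C_2\log N$ and output length $\lfloor k^{1/C_2}\rfloor$.
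\end{lemma}

We use the second extractor as a sampler, following Zuckerman~\cite{Zuc97}.

\begin{corollary}\label{cor:samp}
For all large $N$ there is a $D$ with $N\le D\le 2N^{C_2}$ for which the following holds. Suppose $k'=\lceil(\ell+\log N)^{C_2}\rceil\le N$. Then there are explicit linear maps $\Samp_1,\dots,\Samp_D:\bits N\to\bits\ell$ such that, for every $B\subseteq\bits\ell$ of density at most $1/N$, fewer than $2^{k'}$ strings $y$ satisfy $|\{i:\Samp_i(y)\in B\}|>2D/N$.
\end{corollary}
\begin{proof}
Take the extractor of Lemma~\ref{lem:li} for entropy $k'$. Pad its seed to $\lceil C_2\log N\rceil$ bits, truncate its output to $\ell$ bits, and enumerate the seeds. If there were $2^{k'}$ such strings, the set $B$ would distinguish the extractor's output on them from uniform with advantage more than $1/N$.
\end{proof}

\subsection{Correlation Breakers}
\begin{lemma}[\cite{CGL16,Coh16}]\label{lem:cb}
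For all $N,t,a,q$ and $\eps$ there are $r,k_{\CB}\le\poly(t,a,q,\log(N/\eps))$ and an explicit function $\CB:\bits N\times\bits r\times\bits a\to\bits q$ with the following property. Suppose that $(\bV,\bV^1,\dots,\bV^t)$ is independent of $(\bR,\bR^1,\dots,\bR^t)$, that $\hmin(\bV)\ge k_{\CB}$, that $\bR$ is uniform, and that $\alpha\notin\{\alpha^1,\dots,\alpha^t\}$. Then
\[\dist\big(\CB(\bV,\bR,\alpha)\mid\{\CB(\bV^j,\bR^j,\alpha^j)\}_{j\in[t]},\bR,\bR^1,\dots,\bR^t\big)\le\eps.\]
\end{lemma}
If $\bR$ is only $\eps'$-close to uniform, a coupling gives the same conclusion with error $\eps+2\eps'$.

\subsection{Resilient Functions and Sandwiching Polynomials}
For $f:\bits D\to\bits{}$ and $Q\subseteq[D]$, let $I_Q(f)$ be the probability that a uniform assignment to the variables outside $Q$ leaves $f$ undetermined.

\begin{lemma}[\cite{CZ19}]\label{lem:cz}
For every constant $\gamma>0$ and all large $D$, there is an explicit monotone $f:\bits D\to\bits{}$, computed by a depth-$4$ circuit of size $D^{O(1)}$, such that $|\E f-1/2|\le D^{-\Omega(1)}$ and $I_Q(f)\le|Q|/D^{1-\gamma}$ for every $Q$.
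\end{lemma}

The next lemma is Braverman's theorem in the dual form given by Bazzi.

\begin{lemma}[\cite{Bra10,Baz09}]\label{lem:brav}
Let $G$ be a Boolean function computed by a constant-depth circuit of size $M$, and let $\xi>0$. There is a real polynomial $p$ of degree at most $\poly(\log(M/\xi))$ such that $p\ge G$ on every Boolean input and $\E p(\bU)\le\E G(\bU)+\xi$.
\end{lemma}

\subsection{Inner Product}
For $u\in\F_{2^b}^{2r}$ let $\IP(u)=\sum_{i=1}^r u_iu_{r+i}$. Let $\Tr:\F_{2^b}\to\F_2$ be the trace.

\begin{lemma}[Lindsey's lemma]\label{lem:ip}
Let $a=2rb$, let $\theta\in\F_{2^b}$ be nonzero, and let $\Phi,\Psi:\bits a\to\mathbb R$. Then
\[\Big|\sum_{u,u'}\Phi(u)\Psi(u')(-1)^{\Tr(\theta\cdot\IP(u+u'))}\Big|\le2^{3a/2}\|\Phi\|_\infty\|\Psi\|_\infty.\]
\end{lemma}
\begin{proof}
The exponent is the sum of a function of $u$, a function of $u'$ and a nondegenerate bilinear form. The sign matrix therefore has orthogonal rows, and its operator norm is $2^{a/2}$. Now use $\|\Phi\|_2\le2^{a/2}\|\Phi\|_\infty$, and the same bound for $\Psi$.
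\end{proof}

\section{Extractors for Sum of Two Sources}\label{sec:ext}
Both theorems rest on the following lemma, which we prove in Section~\ref{sec:seed}.

\begin{lemma}[main lemma]\label{lem:main}
For all $n,d,L\in\mathbb N$ and $0<\delta\le1/2$, there are integers $\kappa,\Lambda\le\poly(d,L,\log(n/\delta))$ and a function $\Seed:\bits n\to\bits d$, computable in time $\poly(n,d,L,1/\delta)$, with the following property.

Let $(\bX,\bX')$ be jointly distributed, with $\hmin(\bX)\ge\kappa$ and $\hmin(\bX'\mid\bX=x)\ge\kappa$ for every $x$ in the support of $\bX$. Let $\hmin(\bY)\ge\kappa$. Then there is a set $\cY$ with $\Pr[\bY\in\cY]\ge1-2^{-L}$, and for every $s\in\bits d$ there is a real function $P_s(x,x',y)$, such that:
\begin{enumerate}
\item $P_s(x,x',y)\ge\one[\Seed(x+y)=\Seed(x'+y)=s]$ for all $x,x',y$. In particular $P_s\ge0$.
\item $\E P_s(\bX,\bX',y)\le(1+\delta)2^{-2d}$ for $y\in\cY$, and $P_s(\cdot,\cdot,y)=1$ for $y\notin\cY$.
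\item $P_s(x,x',y)=\sum_{i=1}^{2^\Lambda}\varphi_i(x,x')\psi_i(y)$ for some functions $\varphi_i,\psi_i$ with values in $[-1,1]$.
\end{enumerate}
\end{lemma}

Take $\bX'$ to be an independent copy of $\bX$. Items 1 and 2 then bound the square of $\Pr[\Seed(\bX+y)=s]$, which gives the following.

\begin{corollary}\label{cor:single}
If $\hmin(\bX),\hmin(\bY)\ge\kappa$, then with probability at least $1-2^{-L}$ over $y\sim\bY$, every $s$ satisfies $\Pr[\Seed(\bX+y)=s]\le(1+\delta)2^{-d}$.
\end{corollary}

\subsection{Multiplicative Error}
\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Let $\eta=\eps/4$, $d=\lceil C_1\log^3(n/\eta)\rceil$ and $L=2d$. Note that $2^{-d}\le\eta$. Take $\Seed$ and $\kappa$ from Lemma~\ref{lem:main}, and choose $C$ so that $k_0\ge\kappa+2d$. Let $m=k-k_0$, and let $E$ be the linear strong $(k,\eta)$-extractor of Lemma~\ref{lem:trev} with seed length $d$ and output length $m$. Define
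\[\Ext(z)=E_{\Seed(z)}(z).\]
Since $d\le k\le n$, the running time is $\poly(n/\delta)$.

Write $p_s(w)=\Pr[E_s(\bX)=w]$, and let $\Gamma_{s,w}$ be the event that $\Seed(\bX+\bY)=s$ and $E_s(\bX)=w$. These events partition the probability space. On $\Gamma_{s,w}$ the output is $w+E_s(\bY)$.

The pairs $(s,w)$ with $p_s(w)<2^{-m-2d}$ have total probability at most $2^{d+m}\cdot2^{-m-2d}\le\eta$. For any other pair, conditioning on $E_s(\bX)=w$ leaves $\bX$ independent of $\bY$, with min-entropy at least $k-m-2d\ge\kappa$. Corollary~\ref{cor:single} then gives
\[\Pr\big[\Gamma_{s,w}\text{ and }(\bY,w+E_s(\bY))\in\mathcal E\big]\le p_s(w)\Big((1+\delta)2^{-d}\Pr[(\bY,w+E_s(\bY))\in\mathcal E]+2^{-L}\Big).\]
We sum over $(s,w)$ and use $2^{d-L}\le\eta$. With $\mathbf S$ uniform and independent of $(\bX,\bY)$, this yields
\[\Pr[(\bY,\Ext(\bX+\bY))\in\mathcal E]\le(1+\delta)\Pr[(\bY,E_{\mathbf S}(\bX)+E_{\mathbf S}(\bY))\in\mathcal E]+2\eta.\]
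Because $E$ is strong, the probability on the right is at most $\Pr[(\bY,\bU_m)\in\mathcal E]+\eta$. The additive error is therefore at most $(1+\delta)\eta+2\eta\le\eps$.
\end{proof}

\subsection{Optimal Entropy Loss}
We now prove Theorem~\ref{thm:main}.

\paragraph{Parameters.}
Set
\[\delta=\eps^2/100,\qquad\lambda=\lceil C_1\log^3(n/\delta)\rceil,\qquad d=5\lambda,\qquad L=2d+\lambda.\]
Note that $n2^{-\lambda}\le\delta$ and $k-m\le\lambda$. Take $\Seed,\kappa,\Lambda$ from Lemma~\ref{lem:main} with these $d,L,\delta$, and put
\[T=\kappa+d+2\lambda,\qquad b=T+\lambda,\qquad j=T-d-(k-m).\]
Then $0\le j\le b$. Let $a$ be the least multiple of $2b$ with
\begin{equation}\label{eq:a}
a/2\ge\Lambda+2b+2d+\lambda.
\end{equation}
Let $k_0=a+T$. All these quantities other than $\delta$ are at most $\poly(\log(n/\eps))$. So we can choose $C$ such that $\log^C(n/\eps)\ge k_0$.

\paragraph{Construction.}
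Parse $s\in\bits d$ as $(s_1,s_2,s_3)$, with lengths $\lambda,\lambda,3\lambda$. We associate three linear maps with $s$.
\begin{itemize}
\item $A_s:\bits n\to\bits a$ is the strong $(a+\lambda,\delta)$-extractor of Lemma~\ref{lem:trev}, with seed $s_1$.
\item $B_s:\bits n\to\bits{k-a-2\lambda}$ is the strong $(k-a-\lambda,\delta)$-extractor of Lemma~\ref{lem:trev}, with seed $s_2$.
\item $p_s:\bits n\to\bits{3\lambda}$ views its input as a polynomial over $\F_2$ of degree less than $n$ and evaluates it at $s_3\in\F_{2^{3\lambda}}$.
\end{itemize}
The concatenation $(A_s(z),B_s(z),p_s(z))$ has $k+\lambda$ bits. Let $h_s(z)$ be its first $k-T$ bits, and let $c_s(z)\in\F_{2^b}$ be the remaining $b$ bits. Since $a\le k-T\le k-2\lambda$, the map $A_s$ is a prefix of $h_s$, and $h_s$ is a prefix of $(A_s,B_s)$. On input $z$ the extractor does the following.
\begin{enumerate}
\item Compute $s=\Seed(z)$.
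\item Let $v_s(z)$ be the first $j$ bits of the product $\IP(A_s(z))\cdot c_s(z)$ in $\F_{2^b}$.
\item Output $\Ext(z)=(s,h_s(z),v_s(z))$.
\end{enumerate}
The output has $d+(k-T)+j=m$ bits, and the running time is $\poly(n/\eps)$.

\paragraph{Analysis.}
The distance in Theorem~\ref{thm:main} equals $\E_{y\sim\bY}\Delta(\Ext(\bX+y);\bU_m)$. This is convex in the law of $\bX$ and linear in the law of $\bY$. We may therefore assume that $\bX$ is uniform on a set $X$ of size $2^k$ and that $\bY$ is uniform on a set $Y$ of size $2^{k_0}$. We first discard a few points for each seed.

\begin{claim}\label{cl:prune}
There are sets $X_s\subseteq X$ and $Y_s\subseteq Y$, for $s\in\bits d$, with the following properties.
\begin{enumerate}
\item[(a)] For every $u$, both $\Pr[\bX\in X_s,\,A_s(\bX)=u]$ and $\Pr[\bY\in Y_s,\,A_s(\bY)=u]$ are at most $2^{-a}$.
\item[(b)] Every nonempty fiber of $h_s$ in $X_s$ has between $2^\kappa$ and $2^T$ points, and $c_s$ is injective on it.
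\item[(c)] For uniform $s$, we have $\E_s\Pr[\bX\notin X_s]\le5\delta$ and $\E_s\Pr[\bY\notin Y_s]\le\delta$.
\end{enumerate}
\end{claim}
\begin{proof}
To form $Y_s$, remove points from each fiber of $A_s$ in $Y$ until at most $2^{k_0-a}$ remain. The fraction removed is $\Delta(A_s(\bY);\bU_a)$, whose average is at most $\delta$.

We form $X_s$ in three steps. First, remove points from each fiber of $(A_s,B_s)$ until at most $2^{2\lambda}$ remain, in a way that depends only on $(s_1,s_2)$. The fraction removed is $\Delta((A_s(\bX),B_s(\bX));\bU_{k-2\lambda})$. Its average is at most $3\delta$. Indeed, each of the two extractors contributes $\delta$, and by Lemma~\ref{lem:chain}, fixing $A_s(\bX)$ leaves min-entropy at least $k-a-\lambda$ except with probability $\delta$. After this step, every fiber of $A_s$ has at most $2^{k-a}$ points and every fiber of $h_s$ has at most $2^T$.

Second, remove every point that has the same value of $(A_s,B_s,p_s)$ as another remaining point. Two distinct points collide under $p_s$ with probability at most $n2^{-3\lambda}$ over $s_3$. So the expected fraction removed is at most $2^{2\lambda}\cdot n2^{-3\lambda}\le\delta$. Now $(h_s,c_s)$ is injective on the remaining points.

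Third, remove every fiber of $h_s$ that has fewer than $2^\kappa$ remaining points. The fraction removed is at most $2^{k-T}\cdot2^{\kappa}/2^k\le\delta$.
\end{proof}

Call a pair $(x,y)$ \emph{kept} if $x\in X_s$ and $y\in Y_s$ for $s=\Seed(x+y)$.

\begin{claim}\label{cl:kept}
The probability $\omega$ that $(\bX,\bY)$ is not kept is at most $14\delta$.
\end{claim}
\begin{proof}
Fix $s$ and let $\gamma_s=\Pr[\bX\notin X_s]$. Suppose that $\gamma_s\ge2^{-d-\lambda}$. Then $\bX$ conditioned on $\bX\notin X_s$ has min-entropy at least $k-d-\lambda\ge\kappa$. By Corollary~\ref{cor:single}, the conditional probability that $\Seed(\bX+\bY)=s$ is at most $(1+\delta)2^{-d}+2^{-L}\le2\cdot2^{-d}$. So for every value of $\gamma_s$,
\[\Pr[\Seed(\bX+\bY)=s,\ \bX\notin X_s]\le2^{-d}(2\gamma_s+\delta).\]
By Claim~\ref{cl:prune}(c), the sum over $s$ is at most $11\delta$. Since $k_0-d-\lambda\ge\kappa$, the same argument applies to $\bY$ and gives $3\delta$.
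\end{proof}

Let $\bX'$ be an independent copy of $\bX$. Let $K_s$ be the probability that $\bX\ne\bX'$, that both $(\bX,\bY)$ and $(\bX',\bY)$ are kept, and that $\Ext(\bX+\bY)$ and $\Ext(\bX'+\bY)$ are equal and begin with $s$.

\begin{claim}\label{cl:coll}
For every $s$, we have $K_s\le(1+3\delta)2^{-d-m}$.
\end{claim}
\begin{proof}
We may assume that $X_s$ is nonempty. Let
\[\mathcal F=\{(x,x')\in X_s\times X_s:h_s(x)=h_s(x')\},\]
and let $\mathcal F^*$ consist of the pairs in $\mathcal F$ with $x\ne x'$. By Claim~\ref{cl:prune}(b), every $x$ satisfies
\begin{equation}\label{eq:fiber}
\Pr[(x,\bX')\in\mathcal F]\le2^{T-k}.
\end{equation}
Conditioned on $\mathcal F$, the pair $(\bX,\bX')$ is a mixture of pairs of independent uniform samples from a single fiber, and each fiber has at least $2^\kappa$ points. This conditional distribution satisfies the hypothesis of Lemma~\ref{lem:main}. Let $P_s$ be the function that the lemma gives for it and $\bY$. By item 2 and \eqref{eq:fiber},
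\begin{equation}\label{eq:mean}
\E\big[\one_{\mathcal F}(\bX,\bX')P_s(\bX,\bX',\bY)\big]\le2^{T-k}\big((1+\delta)2^{-2d}+2^{-L}\big)\le(1+2\delta)2^{T-k-2d}.
\end{equation}
By item 1 and the linearity of $h_s$,
\begin{equation}\label{eq:Ks}
K_s\le\E\Big[\one_{\mathcal F^*}(\bX,\bX')\,\one_{Y_s}(\bY)\,P_s(\bX,\bX',\bY)\,\one[v_s(\bX+\bY)=v_s(\bX'+\bY)]\Big].
\end{equation}

For $(x,x')\in\mathcal F^*$ we have $A_s(x)=A_s(x')$, and $e=c_s(x+x')$ is nonzero by Claim~\ref{cl:prune}(b). So $v_s(x+y)+v_s(x'+y)$ is the first $j$ bits of $e\cdot\IP(A_s(x)+A_s(y))$. Truncation to $j$ bits is a surjective linear map. Hence there is a fixed $j$-dimensional $\F_2$-subspace $\Theta\subseteq\F_{2^b}$ such that
\[\one[v_s(x+y)=v_s(x'+y)]=2^{-j}\sum_{\theta\in\Theta}(-1)^{\Tr(\theta e\cdot\IP(A_s(x)+A_s(y)))}.\]
Substitute this into \eqref{eq:Ks}. Since $P_s\ge0$, the term $\theta=0$ contributes at most $(1+2\delta)2^{T-k-2d-j}$ by \eqref{eq:mean}.

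Now fix $\theta\ne0$. Expand $P_s=\sum_i\varphi_i\psi_i$ by item 3, and split the expectation according to the value of $e$. This gives at most $2^{\Lambda+b}$ sums of the form
\[\sum_{u,u'}\Phi(u)\Psi(u')(-1)^{\Tr(\theta e\cdot\IP(u+u'))},\]
where
\begin{align*}
\Phi(u)&=\E\big[\one_{\mathcal F^*}(\bX,\bX')\,\one[c_s(\bX+\bX')=e,\ A_s(\bX)=u]\,\varphi_i(\bX,\bX')\big],\\
\Psi(u')&=\E\big[\one_{Y_s}(\bY)\,\one[A_s(\bY)=u']\,\psi_i(\bY)\big].
\end{align*}
Claim~\ref{cl:prune}(a) and \eqref{eq:fiber} give $\|\Phi\|_\infty\le2^{-a}2^{T-k}$ and $\|\Psi\|_\infty\le2^{-a}$. Since $\theta e\ne0$, Lemma~\ref{lem:ip} bounds each sum by $2^{-a/2}2^{T-k}$ in absolute value. There are fewer than $2^j$ nonzero $\theta$, each with weight $2^{-j}$. By \eqref{eq:a} and $j\le b$, their total contribution is at most
\[2^{\Lambda+b-a/2}\cdot2^{T-k}\le\delta\cdot2^{T-k-2d-j}.\]
The claim follows because $T-k-2d-j=-d-m$.
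\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f_y(o)=\Pr[\Ext(\bX+y)=o\text{ and }(\bX,y)\text{ is kept}]$. Then $\E_y\sum_of_y(o)=1-\omega$. Separating the case $\bX=\bX'$ and using Claim~\ref{cl:coll}, we get
\[\E_y\sum_of_y(o)^2\le2^{-k}+\sum_sK_s\le2^{-k}+(1+3\delta)2^{-m}.\]
Together with Claim~\ref{cl:kept}, this gives
\[2^m\E_y\sum_o\big(f_y(o)-2^{-m}\big)^2\le2^{m-k}+3\delta+2\omega\le\eps^2+31\delta=1.31\,\eps^2.\]
By Cauchy--Schwarz, $\E_y\sum_o|f_y(o)-2^{-m}|\le1.15\,\eps$. Restoring the pairs that are not kept adds at most $\omega$ to this sum. Hence
\[\Delta\big((\bY,\Ext(\bX+\bY));(\bY,\bU_m)\big)\le\tfrac12(1.15\,\eps+14\delta)\le\eps.\qedhere\]
\end{proof}

\section{Construction of the Seed}\label{sec:seed}
In this section we prove Lemma~\ref{lem:main}. We first construct the rows. Lemmas~\ref{lem:row} and~\ref{lem:good} adapt the reduction from affine to standard correlation breakers, and the analysis of shifted seeds, in \cite{CL22}. We give the proofs because we also need each row to read its input through only a few linear measurements.

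\subsection{The Rows}
Fix $N,D,t,d$ and an error $\eps_0$, and let $\lambda_0=\lceil C_1\log^3(N/\eps_0)\rceil$. Take $\CB$, $r$ and $k_{\CB}$ from Lemma~\ref{lem:cb}, with $t$ tamperings, advice from $[D]$, output length $\lambda_0$ and error $\eps_0$. Put
\[\ell=(t+1)(\lambda_0+r)+k_{\CB}+\lambda_0,\qquad\kappa_0=(t+1)(r+d)+2\lambda_0,\]
and assume that both are at most $N$. Let $\LExt_1$ and $\LExt_2$ be the extractors of Lemma~\ref{lem:trev} with input length $N$, seed length $\lambda_0$ and error $\eps_0$. Their output lengths are $r$ and $d$, and they work for min-entropy $r+\lambda_0$ and $d+\lambda_0$ respectively. For $z\in\bits N$, $\sigma\in\bits\ell$ and $i\in[D]$, define $\Row(z,\sigma,i)$ as follows.
\begin{enumerate}
\item Compute $\rho=\LExt_1(z,\bar\sigma)$, where $\bar\sigma$ is the first $\lambda_0$ bits of $\sigma$.
\item Compute $q=\CB(\sigma,\rho,i)$, with $\sigma$ padded by zeros to $N$ bits.
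\item Output $\LExt_2(z,q)$.
\end{enumerate}

\begin{lemma}\label{lem:row}
Let $\hmin(\bA)\ge\kappa_0$, and let $\bA$ be independent of $\bG=(\bB,\bV,\bV^1,\dots,\bV^t)$, where $\bV$ is uniform on $\bits\ell$. If $i\notin\{i_1,\dots,i_t\}$, then
\[\dist\big(\Row(\bA+\bB,\bV,i)\mid\{\Row(\bA+\bB,\bV^j,i_j)\}_{j\in[t]},\bG\big)=O(\eps_0).\]
\end{lemma}
\begin{proof}
Let $\bR,\bQ$ be the values of $\rho,q$ in the computation with $(\bV,i)$, and let $\bR^j,\bQ^j$ be their values in the computation with $(\bV^j,i_j)$. We reveal information in stages. Each new item is a function of the earlier items and just one of $\bA$ and $\bG$. So $\bA$ and $\bG$ remain conditionally independent throughout.

Let $\bZ_1$ consist of the prefixes $\bar\bV,\bar\bV^j$ and the values $\LExt_1(\bB,\bar\bV),\LExt_1(\bB,\bar\bV^j)$. It is a function of $\bG$ with $(t+1)(\lambda_0+r)$ bits. By linearity, once $\bZ_1$ is fixed, $\bR$ and the $\bR^j$ are functions of $\bA$. Since $\LExt_1$ is strong, $\dist(\bR\mid\bZ_1)\le\eps_0$. By Lemma~\ref{lem:chain}, $\bV$ has min-entropy at least $k_{\CB}$ given $\bZ_1$, except with probability $\eps_0$. Lemma~\ref{lem:cb} therefore gives
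\[\dist(\bQ\mid\bZ_2)=O(\eps_0),\qquad\text{where }\bZ_2=(\bZ_1,\bR,\{\bR^j\}_j,\{\bQ^j\}_j).\]
Given $\bZ_2$, the string $\bQ$ is a function of $\bG$.

Let $\bZ_3=(\bZ_2,\{\LExt_2(\bA,\bQ^j)\}_j)$. Given $\bZ_2$, the new values are functions of $\bA$, so $\dist(\bQ\mid\bZ_3)=O(\eps_0)$ as well. For each fixed $\bG$, the variable $\bZ_3$ takes at most $2^{(t+1)r+td}$ values. Moreover, the law of $\bA$ given $(\bZ_3,\bG)$ equals its law given $\bZ_3$. By Lemma~\ref{lem:chain}, $\bA$ has min-entropy at least $d+\lambda_0$ given $\bZ_3$, except with probability $\eps_0$. Since $\LExt_2$ is strong and $\bA$ is conditionally independent of $\bG$,
\[\dist(\LExt_2(\bA,\bQ)\mid\bZ_3,\bG)=O(\eps_0).\]
Finally, $\Row(\bA+\bB,\bV,i)=\LExt_2(\bA,\bQ)+\LExt_2(\bB,\bQ)$. The second summand and all the other rows are determined by $(\bZ_3,\bG)$.
\end{proof}

Let $\Samp_1,\dots,\Samp_D:\bits N\to\bits\ell$ be the maps of Corollary~\ref{cor:samp}. The $i$-th row of $z$ is
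\[R_i(z)=\Row(z,\Samp_i(z),i)\in\bits d.\]
Fix a source $\bA$, an index $i$ and a set $J\subseteq[D]$ with $i\in J$ and $|J|\le t$. For $\sigma\in\bits\ell$, let $\err_{\bA,i,J}(\sigma)$ be the maximum of
\[\dist\Big(\Row(\bA+y,\sigma+\Samp_i(\bA),i)\ \Big|\ \{\Row(\bA+y,\sigma^j+\Samp_j(\bA),j)\}_{j\in J\setminus\{i\}}\Big)\]
over all $y\in\bits N$ and all $\sigma^j\in\bits\ell$. Since the maps $\Samp_j$ are linear, every $y$ satisfies
\begin{equation}\label{eq:err}
\dist\big(R_i(\bA+y)\mid\{R_j(\bA+y)\}_{j\in J\setminus\{i\}}\big)\le\err_{\bA,i,J}(\Samp_i(y)).
\end{equation}

\begin{lemma}\label{lem:good}
If $\hmin(\bA)\ge\kappa_0+t\ell+\lambda_0$, then $\E_\sigma\err_{\bA,i,J}(\sigma)=O(\eps_0)$ for uniform $\sigma$.
\end{lemma}
\begin{proof}
Choose $\sigma$ uniformly and independently of $\bA$, and let $y(\sigma)$ and $\sigma^j(\sigma)$ attain the maximum. Condition on $\bW=\{\Samp_j(\bA)\}_{j\in J}$. By Lemma~\ref{lem:chain}, $\bA$ keeps min-entropy at least $\kappa_0$, except with probability $\eps_0$. After this conditioning,
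\[\bB=y(\sigma),\qquad\bV=\sigma+\Samp_i(\bA),\qquad\bV^j=\sigma^j(\sigma)+\Samp_j(\bA)\]
are functions of $\sigma$. Also, $\bV$ is uniform and determines $\sigma$. By Lemma~\ref{lem:row}, adding dummy tamperings if necessary, row $i$ is $O(\eps_0)$-close to uniform given the other rows, $\sigma$ and $\bW$. Dropping $\bW$ gives the claim.
\end{proof}

\subsection{Proof of the Main Lemma}
\paragraph{Parameters.}
Let $N=\lceil(2ndL/\delta)^{C_3}\rceil$ for a large constant $C_3$, and pad all inputs with zeros to $N$ bits. Take $D$ from Corollary~\ref{cor:samp}. Since $D\le2N^{C_2}$, we have $2D/N\le D^{1-2\gamma}$ for the constant $\gamma=1/(4C_2)$. Let $f$ be the function of Lemma~\ref{lem:cz} for this $\gamma$. There is a $\beta=N^{-\Omega(1)}$ such that
\[|\E f-1/2|+I_Q(f)\le\beta\qquad\text{whenever }|Q|\le2D/N.\]
The exponent in $\beta$ does not depend on $C_3$. So for large $C_3$ we have $(1+2\beta)^{2d}\le1+\delta/2$.

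Let $\xi=\delta2^{-2d}/4$. Let $t$ be the degree that Lemma~\ref{lem:brav} gives, at error $\xi$, for a conjunction of $2d$ restrictions of $f$ or of its negation. Put
\[M=(2dD+1)^t,\qquad\zeta=\xi/(4M),\qquad\eps_0=\zeta/(C_4ND^t),\]
where $C_4$ is a large constant. Construct the rows with these parameters. The quantities $t,r,\ell,\kappa_0$ and the $k'$ of Corollary~\ref{cor:samp} are all at most $\poly(d,\log N)$. They are therefore at most $N$ when $C_3$ is large. Set
\[\kappa=\max\{\kappa_0+t\ell+\lambda_0,\ k'+L\}.\]

\paragraph{Construction.}
Let $R_{i,p}$ denote the $p$-th bit of $R_i$. The $p$-th bit of the seed is
\[\Seed(z)_p=f\big(R_{1,p}(z),\dots,R_{D,p}(z)\big),\qquad p\in[d].\]
This can be computed in time $\poly(N)$.

\paragraph{The good rows.}
Let $\bX,\bX',\bY$ be as in Lemma~\ref{lem:main}, and write $\bX'_x$ for $\bX'$ conditioned on $\bX=x$. Define
\[e(\sigma)=\sum_{i,J}\Big(\err_{\bX,i,J}(\sigma)+\E_{x\sim\bX}\err_{\bX'_x,i,J}(\sigma)\Big),\]
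where the sum is over the at most $D^t$ pairs with $i\in J$ and $|J|\le t$. Lemma~\ref{lem:good} gives $\E_\sigma e(\sigma)=O(D^t\eps_0)\le\zeta/N$. By Markov's inequality, the set $B=\{\sigma:e(\sigma)>\zeta\}$ has density at most $1/N$. Let
\[Q(y)=\{i:\Samp_i(y)\in B\},\qquad\cY=\{y:|Q(y)|\le2D/N\}.\]
By Corollary~\ref{cor:samp}, $\Pr[\bY\notin\cY]\le2^{k'-\kappa}\le2^{-L}$.

Fix $y\in\cY$. Call the bits $R_{i,p}(\bX+y)$ and $R_{i,p}(\bX'+y)$ with $i\notin Q(y)$ \emph{good}. For a set $I$ of bits, let $\chi_I$ be their parity, with values in $\{\pm1\}$. We claim that
\begin{equation}\label{eq:bias}
|\E\chi_I|\le2\zeta\qquad\text{for every nonempty set $I$ of at most $t$ good bits.}
\end{equation}
Suppose first that $I$ contains a bit computed from $\bX'+y$. Let $J$ be the set of rows of $\bX'+y$ that meet $I$, and pick any $i\in J$. Given $\bX=x$, the bits computed from $\bX+y$ are constants. By \eqref{eq:err}, the conditional bias of $\chi_I$ is at most $2\,\err_{\bX'_x,i,J}(\Samp_i(y))$. Its average over $x$ is at most $2e(\Samp_i(y))\le2\zeta$, because $i\notin Q(y)$. If instead every bit of $I$ is computed from $\bX+y$, apply \eqref{eq:err} directly to $\bX$. This proves \eqref{eq:bias}.

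\paragraph{The function $P_s$.}
For $y\notin\cY$ set $P_s(\cdot,\cdot,y)=1$. Now fix $y\in\cY$. The rows of $x+y$ and of $x'+y$ have $2d$ columns in total. In each of the two columns with index $p$, replace the bits in the rows $Q(y)$ by $s_p$. Let $G$ be the Boolean function of the good bits which equals $1$ when $f$ takes the value $s_p$ on both modified columns, for every $p$. Since $f$ is monotone,
\[\Seed(x+y)=\Seed(x'+y)=s\quad\Longrightarrow\quad G=1.\]

If the good bits are uniform, the columns are independent. Each one satisfies its condition with probability at most $1/2+\beta$. Hence
\[\E G(\bU)\le(1/2+\beta)^{2d}\le(1+\delta/2)2^{-2d}.\]
By Lemma~\ref{lem:brav}, there is a polynomial $g\ge G$ in the good bits, of degree at most $t$, with $\E g(\bU)\le\E G(\bU)+\xi$. Define $P_s(x,x',y)$ to be the value of $g$ on the good bits computed from $x+y$ and $x'+y$. Item 1 follows.

Write $g=\sum_{|I|\le t}\hat g_I\chi_I$. There are at most $M$ terms. Because $g\ge0$, every coefficient satisfies $|\hat g_I|\le\E g(\bU)\le2$. So \eqref{eq:bias} gives
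\[\E P_s(\bX,\bX',y)\le\E g(\bU)+4M\zeta\le\E G(\bU)+2\xi\le(1+\delta)2^{-2d}.\]
This is item 2.

It remains to prove item 3. Extend the coefficients by zero to all sets $I$ of at most $t$ of the $2dD$ bits. Then for all $x,x',y$,
\[P_s(x,x',y)=\sum_{|I|\le t}\hat g_I(y)\,\chi_I(x,x',y),\qquad|\hat g_I(y)|\le2,\]
where for $y\notin\cY$ only the constant term is nonzero.

The row $R_i(z)$ is computed from three linear measurements of $z$, namely $\Samp_i(z)$, $\rho$ and the output. Each measurement is chosen according to the results of the earlier ones. Suppose one party holds $(x,x')$ and another holds $y$. They can evaluate a linear map on $x+y$ or on $x'+y$ by exchanging its values on their own inputs. So they can compute one row with $2(\ell+r+d)$ bits of communication, and $\chi_I$ with $w=2t(\ell+r+d)$ bits.

The inputs that lead to a given transcript form a rectangle. Thus $\chi_I$ is a sum of at most $2^w$ terms $\pm\varphi(x,x')\psi(y)$, where $\varphi$ and $\psi$ take values in $\{0,1\}$. Absorb the sign and $\hat g_I(y)/2$ into $\psi$, and list each term twice. This gives item 3 with
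\[\Lambda=w+1+\lceil\log M\rceil\le\poly(d,L,\log(n/\delta)),\]
and completes the proof of Lemma~\ref{lem:main}.\qed

\end{document}
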